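# Infinite staircases for all polydisks and all rational convex toric domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine every $\beta\ge1$ for which the ellipsoid embedding function of the polydisk $P(1,\beta)$ has an infinite staircase. Apart from $\beta=1$, these values form a countable union of Cantor sets, described by billiard trajectories in a square. We also show that no infinite staircase of a finite type convex toric domain accumulates at a rational point. Finally, we prove the conjecture of Cristofaro-Gardiner, Holm, Mandini and Pires that a rational convex toric domain with an infinite staircase comes from a reflexive polygon.

## 1. Introduction

Let $X$ be a convex toric domain of finite type, with negative weight expansion $(b;b_1,\dots,b_n)$. It is *rational* if these weights are rational. Put
$$P=3b-\sum b_i,\qquad V=b^2-\sum b_i^2 .$$
These are the affine perimeter and twice the area of the moment polygon. For $s\geq 1$ let
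$$c_X(s)=\inf\{\lambda : E(1,s)\text{ embeds symplectically in }\lambda X\}.$$
We say that $X$ has an *infinite staircase* if $c_X$ has infinitely many nonsmooth points.

**Accumulation theorem** [CGHMP, Theorem 1.13]. *If $X$ has an infinite staircase, then $(1+z)^2/z=P^2/V$ has a solution $z=\operatorname{acc}(X)\ge1$, the nonsmooth points accumulate at $z$, and $c_X(z)=\sqrt{z/V}$.*

We call $X$ *unobstructed* if the last equality holds. Put $z_*=3+2\sqrt2$ and $\tau(z)=\sqrt{z^2-6z+1}$. The map $\beta\mapsto z=\operatorname{acc}P(1,\beta)$ is an increasing bijection $[1,\infty)\to[z_*,\infty)$, with inverse
$$\beta=\frac{z+1+\tau(z)}{z+1-\tau(z)} .$$

### Previous results

The polydisk $P(1,\beta)$ has an infinite staircase for $\beta=1$ [FM] and for no other integer $\beta$ [CGFS]. Usher [U] found countably many irrational examples. Farley, Holm, Magill, Schroder, Wang, Weiler and Zabelina [F+] added $\beta=(6+5\sqrt{30})/12$, with accumulation point $[\overline{8,6,4,2}]$, and conjectured many more.

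Magill [M1] recently constructed the expected family of perfect classes for $S^2\times S^2$. She reports forthcoming work of McDuff and Siegel showing that the family is complete, and notes that the staircases remain unclassified. See [M2] for related work on full fillings.

For the one-point blowups $H_b$, with weights $(1;b)$, the classification is known [BHM, MM, MMW, MPW]. In particular, $H_b$ has an infinite staircase exactly when it is unobstructed and $\operatorname{acc}(H_b)$ is irrational [MPW]. The reflexive polygon conjecture [CGHMP, Conjecture 1.23] was known for ellipsoids [CG2], integral polydisks [CGFS] and the $H_b$ [MPW].

### New results

Fix an integer $m\ge4$ and label the lines of the square grid as follows.

- The vertical line $x=i$ has label $m+3$ for even $i$, and $m-1$ for odd $i$.
- The horizontal line $y=j$ has label $m-3$ for even $j$, and $m+1$ for odd $j$.

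For irrational $\theta>0$, let $a_1,a_2,\dots$ be the labels of the lines crossed by the ray $y=\theta x$, $x>0$. This is the sequence of sides hit by a billiard ball shot from a corner of a square. Define, in continued fraction notation,
$$\zeta_m(\theta)=[m+3,a_1,a_2,\dots],\qquad \mathcal C_m=\overline{\{\zeta_m(\theta):\theta>0\text{ irrational}\}} .$$
We will see that $\mathcal C_m$ is a Cantor set. With $S(z)=6-1/z$ and $R(z)=6+1/(z-6)$, put
$$\mathcal C^+=\bigcup_{m\ge5\text{ odd}}\mathcal C_m,\qquad \mathcal C=\bigcup_{i\ge0}S^i\big(\mathcal C^+\cup R(\mathcal C^+)\big).$$

**Theorem A.** *Let $\beta>1$ and $z=\operatorname{acc}P(1,\beta)$. The following are equivalent.*

1. *$P(1,\beta)$ has an infinite staircase.*
2. *$z\in\mathcal C$.*
3. *$z$ is irrational and $P(1,\beta)$ is unobstructed.*

**Theorem B.** *If a finite type convex toric domain has an infinite staircase, then its accumulation point is irrational.*

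**Theorem C.** *If a rational convex toric domain has an infinite staircase, then its moment polygon is a scaling of a reflexive polygon. In particular, $\beta=1$ is the only rational $\beta\geq1$ for which $P(1,\beta)$ has an infinite staircase.*

The staircase of [F+] is the single point $\lim_{\theta\downarrow1}\zeta_5(\theta)$ of $\mathcal C_5$. In Section 8 we deduce Conjectures 1.1.2, 1.2.1 and 4.4.1 of [F+]. Theorem B was predicted in [MPW, Remark 1.2.2]. Theorem C is [CGHMP, Conjecture 1.23]. As explained there, it shows that the twelve examples of that paper are the only rational ones up to scaling.

**Sources of ideas.** The coordinates $(p,q,t)$, the symmetries and the mutation rule come from [U, MM, MMW]. The effect of mutation on continued fractions was studied in [MPW]. The perfect classes we use are those of [MMW, M1]; we construct them again in the form we need. Our use of nodal anticanonical curves and of the Orevkov twist follows [MSi]. The proof of Theorem B adapts the idea of supraminimal curves [DHKRS, E]. The link between Theorem C and lattice point counts is from [CGHMP, §6]; see also [CGLS]. The last step of that proof is a coboundary argument in the spirit of [Pe].

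## 2. Standard facts

Consider a blowup of $\mathbb P^2$ at three or more points, possibly infinitely near. It has the usual basis $H,E_1,E_2,\dots$ and canonical class $K$. We identify classes with their pullbacks to further blowups.

The *Cremona group* is generated by permutations of the $E_i$ and the reflection in $H-E_1-E_2-E_3$. The *exceptional classes* form the orbit of $E_1$. The class of a $(-1)$-curve is exceptional, and distinct exceptional classes intersect nonnegatively [N].

Put $\chi(B)=1+\frac12(B^2-K\cdot B)$ and
$$\mathcal B=\{B\text{ integral}:\chi(B)\ge1,\ B\cdot H\ge0\}.$$
By Riemann–Roch, these classes are effective on every such blowup. The set $\mathcal B$ is Cremona invariant, because $2H-E_1-E_2-E_3$ is nef on a general blowup. Hence it contains the exceptional classes.

Call a real class *positive* if it pairs nonnegatively with $\mathcal B$. A class that is nef on some blowup is positive.

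Given $X$, let $Y$ be a blowup of $\mathbb P^2$ at $n$ points and $\omega=bH-\sum b_iE_i$. Then $P=-K\cdot\omega$ and $V=\omega^2$.

Choose local coordinates at a point of $Y$. A smooth subdivision $\Sigma$ of the quadrant defines a sequence of toric blowups $Y_\Sigma\to Y$ over this point. There is one exceptional curve $D_v$ for each primitive interior ray $v=(p,q)$. For $(y,x)$ on an interior ray, set
$$W(y,x)=\sum_{v=(p,q)}\min(px,qy)\,D_v .$$
In the basis of total transforms, the coefficients of $W(y,x)$ are the weight expansion of $E(x,y)$. For interior rays $u$ and $v=(p,q)$,
$$W(v)\cdot D_u=-\delta_{uv},\qquad K\cdot W(v)=1-p-q,\qquad W(y,x)\cdot W(v)=-\min(px,qy).$$
We always take $\Sigma$ fine enough to contain the rays under discussion.

**Embedding criterion** ([CG1, Theorem 2.1] with [Mc, Proposition 3.2]; see also [H2]). *For rational $y/x\ge1$, we have $c_X(y/x)\le1/x$ if and only if $\omega-W(y,x)$ is positive.*

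If $C$ is an exceptional class or a curve $D_v$, then $\chi(B-C)=\chi(B)-B\cdot C-1$. Consequently
$$B\in\mathcal B,\quad B\cdot C<0\quad\Longrightarrow\quad B-C\in\mathcal B. \tag{2.1}$$
Indeed, this is clear when $C\cdot H=0$, and Cremona invariance gives the remaining cases. The passage from $B$ to $B-C$ lowers the degree with respect to an ample divisor on $Y_\Sigma$. So it can be repeated only finitely often.

## 3. Proof of Theorem B

**Lemma 3.1.** *Let $\alpha$ be positive, with $\alpha^2=0$ and $g=-K\cdot\alpha>0$. Then $\alpha=\frac g2F$ with $F$ in the Cremona orbit of $H-E_1$.*

*Proof.* A positive class $dH-\sum m_iE_i$ has $m_i\ge0$ and $m_i+m_j\le d$ for $i\neq j$. So $d$ attains a minimum on the closure of the orbit of $\alpha$. Order a minimizer so that $m_1\ge m_2\ge\cdots$. Minimality gives $d\ge m_1+m_2+m_3$. Therefore
$$0=d^2-\sum m_i^2\ \ge\ d^2-m_1^2-m_2^2-m_3(3d-g-m_1-m_2)\ \ge\ 2(m_1m_2-m_3^2)+gm_3 .$$
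The last inequality follows by decreasing $d$ to $m_1+m_2+m_3$. Thus $m_3=m_2=0$, and the minimizer is $\frac g2(H-E_1)$.

Now take a member of the orbit itself close to this class, and put $\varepsilon=d-m_1$. Then $m_i\le\varepsilon$ for $i\ge2$, so $0\ge\varepsilon(d+m_1-\sum_{i\ge2}m_i)$. The bracket is close to $g$. Hence $\varepsilon=0$. ∎

**Corollary 3.2.** *The set where $c_X(s)>\sqrt{s/V}$ is dense in $[1,\operatorname{acc}X)$.*

*Proof.* Suppose that $c_X(s)=\sqrt{s/V}$ at $s=p/q<\operatorname{acc}X$, and put $x=\sqrt{V/s}$. Lemma 3.1 applies to $\alpha=\omega-W(sx,x)$, with $g>P-x(1+s)>0$. Hence $x/q=\alpha\cdot D_{(p,q)}$ is a positive integer multiple of $g/2$. This bounds $q$ on compact subsets of $[1,\operatorname{acc}X)$. ∎

**Lemma 3.3.** *Let $\alpha$ be a nonnegative combination of classes $C_j$, each exceptional or equal to some $D_v$. If $\alpha\cdot C_j\ge0$ for all $j$, then $\alpha$ is positive.*

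*Proof.* Suppose that $B\in\mathcal B$ and $\alpha\cdot B<0$. Then $B\cdot C_j<0$ for some $j$. By (2.1), $B-C_j\in\mathcal B$, and still $\alpha\cdot(B-C_j)<0$. This could be repeated forever, which is impossible. ∎

*Proof of Theorem B.* Suppose that $X$ is unobstructed and $\operatorname{acc}X=p/q$ in lowest terms. We show that $c_X$ has only finitely many nonsmooth points near $p/q$.

Scale so that $P=p+q$ and $V=pq$, and put $v=(p,q)$. Fix a side of $p/q$. Choose a subdivision $\Sigma_0$, with at least three interior rays, in which the neighbour $u$ of $v$ on that side is interior. By Lemma 3.1, the class $F=2\omega-2W(v)$ is Cremona equivalent to $H-E_1$.

Since $\chi(F)=2$ and $F\cdot D_u=0$, we have $F-D_u\in\mathcal B$. Apply (2.1) with the curves $D_r$ for as long as possible. We obtain
$$G=F-D_u-Z\in\mathcal B,$$
where $Z$ is a nonnegative combination of the $D_r$, and $G\cdot D_r\ge0$ for all $r$. We have $G\cdot F=-Z\cdot F\le0$. As $F$ is positive, $G\cdot F=0$.

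In a Cremona basis with $F=H-E_1$, we can therefore write $G=aF-\sum_{i\ge2}m_iE_i$. The condition $\chi(G)\ge1$ says that $a\ge\sum m_i(m_i+1)/2$. So $G$ is a sum of classes of the forms $F-E_i$ and $E_i$. Write $G=G_1+\dots+G_k$ with each $G_j$ exceptional.

Let $(y,x)$ have rational slope, lie strictly between the rays $u$ and $v$, and satisfy $xy\le V$. Refine $\Sigma_0$ to contain its primitive ray $r_0=\kappa(y,x)$, and pull back the classes above. Put $\alpha=\omega-W(y,x)$ and $N=2\alpha-G$.

The class $N$ is a combination of the $D_r$, and $N\cdot D_r\le0$ for $r\ne r_0$. The pullback of $D_u$ contains $D_{r_0}$ with multiplicity $\kappa|px-qy|$. So the coefficient of $D_{r_0}$ in $N$ is at least
$$\kappa\big(2\min(px,qy)+|px-qy|-2xy\big)=\kappa(px+qy-2xy)\ge0 .$$
Here we used $px+qy\ge2\sqrt{pqxy}\ge2xy$.

Write $N=N_+-N_-$ with $N_\pm$ effective and without common components. Then $N_-$ does not contain $D_{r_0}$, so $0\ge N\cdot N_-\ge-N_-^2$. Negative definiteness gives $N_-=0$.

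Apply Lemma 3.3 to $2\alpha=\sum G_j+N$. It shows that $\alpha$ is positive if and only if $\alpha\cdot G_j\ge0$ for all $j$.

The $G_j$ live on $Y_{\Sigma_0}$, and the pushforward of $W(y,x)$ to $Y_{\Sigma_0}$ is linear between $u$ and $v$. Thus $\alpha\cdot G_j=\omega\cdot G_j-x\varphi_j(y/x)$ for fixed affine functions $\varphi_j$. Small ellipsoids embed, so $\omega\cdot G_j\geq0$, and indices with $\omega\cdot G_j=0$ impose no condition. By continuity,
$$c_X(s)=\max\Big\{\sqrt{s/V},\ \max_{\omega\cdot G_j>0}\frac{\varphi_j(s)}{\omega\cdot G_j}\Big\}$$
on a one-sided neighbourhood of $p/q$. This function has finitely many nonsmooth points. The side was arbitrary, so the accumulation theorem finishes the proof. ∎

## 4. Proof of Theorem C

Suppose that $X$ is rational and has an infinite staircase. Scale so that $\omega$ is integral and primitive. Let $x<y$ satisfy
$$x+y=P,\qquad xy=V .$$
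Then $y/x=\operatorname{acc}X$ and $c_X(y/x)=1/x$. By Theorem B, $x$ and $y$ are quadratic irrationals. We will prove that $V$ divides $P$.

For integers $T\ge0$, let
$$L(T)=\#\{(i,j)\in\mathbb Z_{\ge0}^2: ix+jy\le T\},\qquad \Delta(T)=L(T)-\frac{T^2+PT}{2V}.$$

**Step 1: $\Delta$ is bounded below.** ECH capacities $c_k$ are monotone under embeddings and scale linearly. The number $c_k(E(x,y))$ is the $(k+1)$-st smallest of the numbers $ix+jy$ [H1]. Also [CG1, Appendix A]
$$c_k(X)=\inf_l\Big\{c_{k+l}(B^4(b))-c_l\Big(\bigsqcup B^4(b_i)\Big)\Big\}.$$

Let $A=dH-\sum m_iE_i$ be integral, with $d,m_i\ge0$ and $k=\chi(A)-1\ge0$. Take $l=\sum m_i(m_i+1)/2$, so that $k+l=d(d+3)/2$. The first term is then $db$, and the second capacity is at least $\sum m_ib_i$. So $c_k(E(x,y))\le c_k(X)\le\omega\cdot A$. This means that
$$L(\omega\cdot A)\ge\chi(A).$$

By primitivity, there are integral classes $A_r$ with $\omega\cdot A_r=r$ for $0\le r<V$. Take $A=A_r+j\omega$ with $j$ large, and $T=\omega\cdot A=r+jV$. The quantity $\chi(A)-(T^2+PT)/(2V)$ does not depend on $j$. This proves Step 1. Fix a constant $C_0$ with $g:=\Delta+C_0\ge0$.

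**Step 2: the means of $g$ are bounded along a sequence.** For $s>0$ put
$$M_s(f)=(1-e^{-s})\sum_{T\ge0}f(T)e^{-sT},\qquad \psi(u)=\{u\}-\tfrac12,\qquad \Psi(s)=\sum_{k\ge1}\psi(kx)e^{-sk}.$$
Since $x$ has bounded partial quotients, $\sum_{k\le N}\psi(kx)=O(\log N)$ [HL]. Partial summation gives $\Psi(s)=O(\log(1/s))$ as $s\to0$.

Because $x+y=P$ is an integer,
$$M_s(L)=\sum_{i,j\ge0}e^{-s\lceil ix+jy\rceil}=\frac{1+\sum_{k\ge1}e^{-s\lceil kx\rceil}+\sum_{k\ge1}e^{-s\lceil ky\rceil}}{1-e^{-sP}} .$$
From $\lceil kx\rceil=kx+\frac12-\psi(kx)$ we get
$$\sum_{k\ge1}e^{-s\lceil kx\rceil}=e^{-s/2}\Big(\frac1{sx}-\frac12+s\Psi(sx)\Big)+O(s).$$
The same formula holds for $y$, with $-s\Psi(sy)$ as the third term, because $\psi(ky)=-\psi(kx)$. Hence
$$M_s(L)=\frac1{s^2V}+\frac{P-1}{2sV}+\frac{\Psi(sx)-\Psi(sy)}P+O(1).$$
Also $M_s(T)=s^{-1}+O(1)$ and $M_s(T^2)=2s^{-2}-s^{-1}+O(1)$. Therefore
$$M_s(g)=\frac{\Psi(sx)-\Psi(sy)}P+O(1).$$

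Take $s_j=(x/y)^j$, so that $s_jy=s_{j-1}x$. The sum over $j$ telescopes, giving $\sum_{j\le J}M_{s_j}(g)=O(J)$. So the nonnegative numbers $M_{s_j}(g)$ have a bounded subsequence.

**Step 3: $V$ divides $P$.** Along a further subsequence, the positive measures $\varphi\mapsto M_s\big(g(T)\varphi(T/x)\big)$ on $\mathbb R/\mathbb Z$ converge weakly to a finite measure $\nu$.

For $T\ge P$, the difference $L(T)-L(T-P)$ counts the lattice points with $ij=0$. So it equals $1+\lfloor T/x\rfloor+\lfloor T/y\rfloor$. Since $1/x+1/y=P/V$, we obtain
$$g(T)-g(T-P)=-\psi(T/x)+\psi(T/x-TP/V). \tag{4.1}$$

Let $N$ be the denominator of $P/V$, and put $\theta=P/x$. By Weyl's theorem, $T/x$ is equidistributed mod 1 along each residue class mod $N$. Multiply (4.1) by $\varphi(T/x)$ with $\varphi$ continuous, apply $M_s$, and pass to the limit. Writing $\nu_\theta$ for the translate of $\nu$ by $\theta$, we find
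$$\nu-\nu_\theta=f(u)\,du,\qquad f(u)=-\psi(u)+\frac1N\sum_{j=0}^{N-1}\psi(u-j/N).$$

Translation preserves the Lebesgue decomposition. So the density $h\in L^1$ of the absolutely continuous part of $\nu$ satisfies $h(u)-h(u-\theta)=f(u)$. Taking Fourier coefficients gives
$$(1-e^{-2\pi ik\theta})\,\hat h(k)=\frac1{2\pi ik}\qquad\text{whenever }N\nmid k .$$

Suppose that $N>1$. Consecutive convergents of the irrational number $\theta$ have coprime denominators. So there are infinitely many $k>0$ with $N\nmid k$ and $\operatorname{dist}(k\theta,\mathbb Z)<1/k$. For these $k$ we have $|\hat h(k)|\ge1/(4\pi^2)$. This contradicts the Riemann–Lebesgue lemma. Hence $N=1$.

**Conclusion.** Scale $X$ by the integer $P/V$. The weights are still integers, so the moment polygon is a lattice polygon, and now $P=V$. Pick's formula $V=2I+P-2$ shows that the number $I$ of interior lattice points is one. So the polygon is reflexive. A lattice rectangle with sides along the axes and one interior point is a square, which gives the last assertion. ∎

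## 5. Perfect classes

From now on, $Y$ is either $\mathbb P^1\times\mathbb P^1$ or the one-point blowup $\mathbb F_1$ of $\mathbb P^2$. The class of $P(1,\beta)$, with weights $(1+\beta;\beta,1)$, is the pullback of the class of bidegree $(\beta,1)$ on $\mathbb P^1\times\mathbb P^1$. The terminology of Section 2 applies after a further blowup. The surface $\mathbb F_1$ is needed only in Section 8.

For a class $A$ on $Y$, put $P(A)=-K\cdot A$. Put $t(A)=2(d-f)$ if $A$ has bidegree $(d,f)$, and $t(A)=3f-d$ if $A=dH-fE_1$. In both cases
$$8A\cdot A'=P(A)P(A')-t(A)t(A').$$

For $z>z_*$, let $\omega_z$ be the ample class with $P=z+1$ and $t=\tau(z)$. Then $\omega_z^2=z$. The corresponding domain $X_z$ is a scaled polydisk, or a scaled $H_b$ with $b>1/3$, and $\operatorname{acc}X_z=z$. We call $z$ *unobstructed* if $X_z$ is, that is, if $c_{X_z}(z)=1$.

Choose an irreducible nodal anticanonical curve $D\subset Y$. Form $Y_\Sigma$ at the node, with the two branches as coordinate axes. The reduced preimage $\partial=\widetilde D+\sum D_v$ of $D$ is anticanonical.

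Let $p,q>0$ be coprime, and let $A_e$ be an integral class with $P(A_e)=p+q$ and $t(A_e)=t$. We write $e=(p,q,t)$ for the class $A_e-W(p,q)$, and call $p/q$ its *centre*. This class meets $D_{(p,q)}$ once and has intersection zero with the other components of $\partial$. Moreover
$$e\cdot e'=\tfrac18\big((p+q)(p'+q')-tt'\big)-\min(pq',p'q). \tag{5.1}$$

We call $e$ *perfect* if it is exceptional. Then $t^2=Q(p,q)+8$, where $Q=p^2-6pq+q^2$. Perfectness is a numerical condition. It does not depend on $D$, and it is symmetric in $p$ and $q$.

We use (5.1) for real triples as well, and put $\mathbf a(z)=(z,1,\tau(z))$.

**Lemma 5.1.** *Every irreducible curve $C\not\subset\partial$ with $C^2<0$ is a $(-1)$-curve. Its class is perfect or pulled back from $Y$. Every perfect class is represented by such a curve.*

*Proof.* As $D$ is ample, $-K\cdot C=\partial\cdot C\ge1$. Adjunction shows that $C$ is a $(-1)$-curve with $\partial\cdot C=1$. If $C$ meets $D_{(p,q)}$, its class is $A-W(p,q)$, and $K\cdot C=-1$ gives $P(A)=p+q$. If $C$ meets $\widetilde D$, its class is a pullback.

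A perfect class $e$ is effective and has negative square. So it has a component $C$ with $e\cdot C<0$. Then $C^2<0$ and $C\not\subset\partial$. Both classes are exceptional, so they are equal. ∎

**Lemma 5.2.** *Fix $z>z_*$ and put $c=c_{X_z}$,*
$$\mu_e(s)=\frac{\min(p,qs)}{\omega_z\cdot A_e},\qquad h(s)=\max\Big\{\sqrt{\frac sz},\ \frac{1+s}{1+z}\Big\}.$$

- *(a) For every perfect $e$ we have $c\ge\mu_e$. Moreover $\max(c,h)=\max(h,\sup_e\mu_e)$, where $e$ runs over perfect classes.*
- *(b) Where $c>h$, the function $c$ is locally the maximum of finitely many $\mu_e$ with $p\ge q$.*
- *(c) The point $z$ is unobstructed if and only if $\mathbf a(z)\cdot e\ge0$ for all perfect $e$.*

*Proof.* For rational $s$, let $\alpha=\omega_z-W(sx,x)$. The inequality $\alpha\cdot e\ge0$ is equivalent to $1/x\ge\mu_e(s)$. So $c\ge\mu_e$.

Now take $1/x=\max(h(s),\sup\mu_e(s))$. Then $\alpha^2\ge0$, $\alpha\cdot\omega_z>0$, $\alpha\cdot D_v\ge0$ and
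$$\alpha\cdot\widetilde D=1+z-x(1+s)\ge0 .$$
By Lemma 5.1, $\alpha$ is nonnegative on every negative curve. By the Hodge index theorem it is nonnegative on the other curves. So $\alpha$ is nef and $c(s)\le1/x$.

This proves (a) for rational $s$. Both sides are nondecreasing, and are nonincreasing after division by $s$. They are therefore continuous, and (a) follows.

The Hodge index theorem also gives $\omega_z\cdot A_e\ge\sqrt{z(pq-1)}$. So for $pq>1$,
$$\mu_e(s)\le\sqrt{\frac{pq}{pq-1}}\,\sqrt{\frac sz}.$$
Also, if $p<q$, exchanging $p$ and $q$ does not decrease $\mu_e$. This gives (b). For (c), put $s=z$ in (a). ∎

**Lemma 5.3 (mutation).** *Let $e,e'$ be perfect with $e\cdot e'=0$, and put $\ell=|pq'-p'q|$. If the first two entries of the triple $e''=\ell(p,q,t)-(p',q',t')$ are positive, then $e''$ is perfect and $e\cdot e''=0$.*

*Proof.* The vector $(p'',q'')$ is primitive, since it is the image of $-(p',q')$ under an integral transvection. By symmetry, assume that $p'/q'<p/q<p''/q''$.

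Let $\langle e,e'\rangle$ be the bilinear form on triples obtained by replacing the minimum in (5.1) by $pq'$. Then
$$\langle e,e\rangle=\langle e',e'\rangle=-1,\qquad \langle e',e\rangle=0,\qquad \langle e,e'\rangle=-\ell .$$
It follows that $e''\cdot e''=-1$, $e\cdot e''=0$ and $e'\cdot e''=1$.

Let $F$ be the sum of the classes $e'$ and $e''$ on $Y_\Sigma$. Then $F^2=F\cdot e=F\cdot e''=0$, $K\cdot F=-2$ and $F\cdot D_v\ge0$. As classes,
$$F=\ell e+\big(\ell W(p,q)-W(p',q')-W(p'',q'')\big).$$
The bracket is a nonnegative combination of the $D_v$, because the minimum is superadditive. The class $e$ is an irreducible curve by Lemma 5.1. So $F$ is effective and nonnegative on its own components. Hence it is nef.

Since $(K-e'')\cdot F<0$ and $\chi(e'')=1$, the class $e''$ is effective. Choose a component $C$ with $e''\cdot C<0$. As in Lemma 5.1, it is a $(-1)$-curve. Also $F\cdot C=0$, since $F$ is nef and $F\cdot e''=0$.

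Now $(e''-C)^2\ge0$ and $(e''-C)\cdot F=0$. By the Hodge index theorem, $e''-C$ is a multiple of $F$. Pairing with $K$ gives $e''=C$. ∎

**Lemma 5.4 (symmetries).** *Let $Y=\mathbb P^1\times\mathbb P^1$ and let $e=(p,q,t)$ be perfect. If $p\ge q$, then $Se=(6p-q,p,t)$ is perfect. If $p>6q$, then $Re=(6p-35q,p-6q,t)$ is perfect.*

*Proof.* Take the interior rays $(1,1),\dots,(6,1)$. Then $\partial$ is the cycle $\widetilde D,D_{(1,1)},\dots,D_{(6,1)}$, with self-intersections $-1,-2,-2,-2,-2,-2,-1$. Contract its first six components in this order. We get a surface $Y'$ with a nodal anticanonical curve $D'$ of square 8.

Since $Y'\setminus D'=Y\setminus D$ contains no complete curve, $D'$ is ample. So $Y'$ is $\mathbb P^1\times\mathbb P^1$ or $\mathbb F_1$. The lattices $K_Y^\perp$ and $K_{Y'}^\perp$ both equal the orthogonal complement of the components of $\partial$. The generator of $K^\perp$ has square $-2$ on $\mathbb P^1\times\mathbb P^1$ and $-8$ on $\mathbb F_1$. Hence $Y'\cong\mathbb P^1\times\mathbb P^1$.

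Passing from $Y$ to $Y'$ reverses the cycle. On $p\le6q$, it sends the ray $(j,1)$ to $(6-j,1)$, so it acts by $(p,q)\mapsto(6q-p,q)$. On $p\ge6q$, it exchanges $(6,1)$ and $(1,0)$, so it acts by $(p,q)\mapsto(6p-35q,p-6q)$.

Apply Lemma 5.1 on $Y'$ to the curves representing $(q,p,t)$ and $(p,q,t)$. This gives perfect classes with the required centres. Both maps preserve $Q$, hence $|t|$. The sign of $t$ can be changed by exchanging the two factors. ∎

Call a perfect class *blocking* if $p\ge q$ and $t\ge3$. Equivalently, $t>0$ and the centre exceeds $z_*$. For such a class, let $r_t\in(0,1)$ satisfy $r_t+r_t^{-1}=t$, and put
$$I_e=\{z>z_*:\ |qz-p|<r_t\,\tau(z)\}.$$

**Lemma 5.5.**

- *(a) If $e$ is blocking, then $I_e$ is an open interval containing $p/q$. The number $\mathbf a(z)\cdot e$ is negative on $I_e$, zero at its two endpoints, and positive elsewhere.*
- *(b) Let $e$ be perfect with $p\ge q$, and let $z>z_*$ be irrational. If $\mathbf a(z)\cdot e=0$, then $e$ is blocking.*
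- *(c) If $z>z_*$ is a limit of centres of distinct blocking classes $e_k$, then $z$ is unobstructed. If also $e\cdot e_k=0$ for all $k$, then $\mathbf a(z)\cdot e=0$.*

*Proof.* Put $\delta=qz-p$ and $\Gamma=(p-3q)(z-3)-8q$. Direct expansion gives
$$8\,\mathbf a(z)\cdot e=\Gamma+4|\delta|-t\tau,\qquad \Gamma^2=(t^2-8)\tau^2+8\delta^2,\qquad \frac{d}{dz}\frac\delta\tau=\frac{\Gamma}{\tau^3}. \tag{5.2}$$

(a) Here $\Gamma>0$, so $\delta/\tau$ increases from $-\infty$ to $q$. With $r=|\delta|/\tau$, the sign of $\mathbf a(z)\cdot e$ is that of $\sqrt{t^2-8+8r^2}+4r-t$. This expression increases with $r$ and vanishes at $r_t$.

(b) By (5.2), $\delta^2-t|\delta|\tau+\tau^2=0$. So $t\ge2$. If $t=2$, then $|\delta|=\tau$ and $\Gamma=-2|\delta|$. But $\Gamma\pm2\delta$ are nonzero integral polynomials in $z$ of degree at most one. This contradicts irrationality.

(c) We have $q_k\to\infty$, so the triples $e_k/q_k$ tend to $\mathbf a(z)$. For each perfect $e$, all but at most one $k$ satisfy $e_k\cdot e\ge0$. Pass to the limit in (5.1) and use Lemma 5.2(c). ∎

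In the second situation of (c), with $e$ blocking, we say that $z$ is *approached along $e$*. It is then an endpoint of $I_e$.

## 6. Billiard sequences

Fix $m\ge4$. We extend $\zeta_m$ to rational slopes. If the ray first meets the lattice at $\xi=(i,j)$ with $i,j\geq1$, end the continued fraction with the mean $k_\xi$ of the labels of the two lines through $\xi$. Put $\zeta_m(0)=m+4$ and $\zeta_m(\infty)=m+2$. For every primitive $\xi=(i,j)\in\mathbb Z_{\geq0}^2$, write $z_\xi=\zeta_m(j/i)$.

At a primitive point, $i$ and $j$ are not both even. Hence
$$\text{vertical label}-\text{horizontal label}=2(-1)^{i+j-1}. \tag{6.1}$$
So the two labels are $k_\xi\pm1$, and $k_\xi\ge2$.

**Lemma 6.1.** *The function $\zeta_m$ is strictly decreasing, and $\mathcal C_m$ is a Cantor set of irrational numbers. Its gaps are the intervals $(\zeta_m(\theta+),\zeta_m(\theta-))\ni\zeta_m(\theta)$ for rational $\theta>0$. Each point of $\mathcal C_m$ is a limit of distinct numbers $z_\xi$.*

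*Proof.* Let $0<\theta<\theta'<\infty$. Choose a lattice point $\xi=(i,j)$ with slope in $[\theta,\theta']$ and with $i+j$ minimal. It is primitive. No lattice point of smaller coordinate sum lies on or between the two rays. So both rays pass through the same squares, up to the square with upper right corner $\xi$.

Give the initial entry $m+3$ index zero. The two continued fractions then first differ at index $i+j-1$. That entry is the vertical label, the mean, or the horizontal label, according as the slope is less than, equal to, or greater than $j/i$. By (6.1) and the alternating order of continued fractions, $\zeta_m(\theta)>\zeta_m(\theta')$. All these values lie in $(m+3,m+4)$, which handles the slopes $0$ and $\infty$.

At an irrational slope, each entry is locally constant, so $\zeta_m$ is continuous there. Infinite continued fractions with bounded entries form a compact set, so $\mathcal C_m$ contains no rational number. In particular, $\zeta_m$ jumps on both sides of every positive rational slope. The remaining claims follow from strict monotonicity. ∎

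Let $v_\xi=(p,q)^{\mathsf T}$ be the primitive positive vector with $p/q=z_\xi$.

**Lemma 6.2.** *Let $\lambda,\eta\in\mathbb Z_{\ge0}^2$ be a lattice basis. Put $\xi=\lambda+\eta$ and $\nu=\lambda+\xi$. Then*
$$v_\nu=|\det(v_\xi,v_\eta)|\,v_\xi-v_\eta .$$

*Proof.* Put
$$T_k=\begin{pmatrix}k&1\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad u_\xi=\binom{k_\xi}{1}.$$
The product of the matrices $T_{k_\xi+1}$ and $T_{k_\xi-1}$, in either order, has the form $U_\xi=u_\xi u_\xi^{\mathsf T}\pm J$.

For a primitive lattice segment, let $\Pi(\cdot,\cdot)$ be the ordered product of the $T_k$ over the labels of the lines crossed by its interior. If the segment lies along a line of label $k$, let $\Pi=T_k^{-1}$ instead.

Put $C_\xi=T_{m+3}\Pi(0,\xi)$. Then $v_\xi=C_\xi u_\xi$ for every primitive $\xi$. This includes the two axis vectors, where $C_{(0,1)}=I$ and $C_{(1,0)}=\left(\begin{smallmatrix}1&6\\0&1\end{smallmatrix}\right)$.

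Write $\Pi=\Pi(\eta,\xi)$. We claim that, for suitable signs in $U_\eta$ and $U_\xi$,
$$C_\xi=C_\eta U_\eta\Pi,\qquad C_\nu=C_\xi U_\xi\Pi^{\mathsf T}. \tag{6.2}$$

The triangle $0,\eta,\xi$ contains no other lattice point. So the segment from $0$ to $\xi$ crosses, in order, the lines crossed from $0$ to $\eta$, the two lines through $\eta$, and the lines crossed from $\eta$ to $\xi$. If $\eta$ or $\lambda$ is an axis vector, the corresponding line through $\eta$ is not crossed, and its matrix is cancelled by the inverse in our convention. This proves the first identity.

The second is the same identity for the basis $\lambda,\xi$. Indeed $\Pi(\xi,\nu)=\Pi^{\mathsf T}$, because the half-turn about $\xi$ preserves labels and each $T_k$ is symmetric.

Since $\nu\equiv\eta$ mod 2, we have $u_\nu=u_\eta$. Put $\ell=u_\eta^{\mathsf T}\Pi u_\xi$. Using $\Pi J\Pi^{\mathsf T}=\pm J$ and $U_\eta Ju_\eta=\pm u_\eta$, we get from (6.2)
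$$v_\nu=\ell v_\xi\pm C_\eta U_\eta\Pi J\Pi^{\mathsf T}u_\eta=\ell v_\xi\pm v_\eta,$$
$$\det(v_\eta,v_\xi)=\pm u_\eta^{\mathsf T}JU_\eta\Pi u_\xi=\pm\ell .$$
By Lemma 6.1, $v_\xi$ is a positive combination of $v_\nu$ and $v_\eta$. So $\ell>0$, and the sign in front of $v_\eta$ is minus. ∎

**Proposition 6.3.** *Let $Y=\mathbb P^1\times\mathbb P^1$ if $m$ is odd, and $Y=\mathbb F_1$ if $m$ is even.*

- *(a) Each $z_\xi$ is the centre of a blocking class $e_\xi$. If $\xi,\eta$ form a lattice basis, then $e_\xi\cdot e_\eta=0$.*
- *(b) Each gap of $\mathcal C_m$ is an interval $I_e$ whose two endpoints are approached along $e$.*
- *(c) The point $\min\mathcal C_m$ is approached along $(m+2,1,m-1)$, and $\max\mathcal C_m$ is approached along $(m+4,1,m+1)$.*

*Proof.* On $\mathbb P^1\times\mathbb P^1$, the classes $(1,1,\pm2)$ and $(3,1,0)$ are exceptional. They are the classes of a fibre through one point and of a $(1,1)$-curve through three points. On $\mathbb F_1$, so are $(1,1,2)$, $(2,1,-1)$ and $(4,1,1)$, which come from lines and a conic.

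Lemma 5.3 with $\ell=2$ now shows that $(k,1,k-3)$ is perfect for all $k\ge1$ with $k\equiv m$ mod 2. Consecutive classes in this list are orthogonal. Set
$$e_{(0,1)}=(m+2,1,m-1),\qquad e_{(1,0)}=(m+4,1,m+1).$$
The class $e_{(0,1)}$ is orthogonal to $(1,1,2)$. Mutating this pair gives
$$e_{(1,1)}=(m^2+3m+1,\ m,\ m^2-3),$$
whose centre is $[m+3,m]=z_{(1,1)}$. By (5.1), these three classes are pairwise orthogonal.

In the notation of Lemma 6.2, suppose that $e_\lambda,e_\xi,e_\eta$ are pairwise orthogonal blocking classes with the right centres. By Lemmas 5.3 and 6.2, the triple $e_\nu=\ell e_\xi-e_\eta$ is perfect, has centre $z_\nu$, and is orthogonal to $e_\xi$.

The centres $z_\xi,z_\eta,z_\nu$ lie on the same side of $z_\lambda$, where pairing with $e_\lambda$ is linear in the triple. So $e_\lambda\cdot e_\nu=0$. By (5.1),
$$\frac{t_\lambda t_\nu}{q_\lambda q_\nu}=(1+z_\lambda)(1+z_\nu)-8\min(z_\lambda,z_\nu)>0,$$
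since both centres exceed $z_*$. So $e_\nu$ is blocking. Induction over the Stern–Brocot tree proves (a).

Let $\xi=\lambda+\eta$. The endpoints of the gap containing $z_\xi$ are the limits of $z_{\lambda+k\xi}$ and $z_{\eta+k\xi}$ as $k\to\infty$. By (a), they are approached along $e_\xi$, so they are the endpoints of $I_{e_\xi}$. This proves (b). For (c), use the vectors $(1,k)$ and $(k,1)$. ∎

## 7. Proof of Theorem A

Take $Y=\mathbb P^1\times\mathbb P^1$. Call an interval $I_e$ *good* if both of its endpoints are approached along $e$.

### The unobstructed set

By Proposition 6.3, $[\min\mathcal C_5,\infty)$ is the disjoint union of $\mathcal C^+$ and good intervals.

The linear maps in Lemma 5.4 preserve $Q$ and absolute determinants. Hence they preserve (5.1), because $8e\cdot e'$ is the polar form of $Q$ plus $4|pq'-p'q|-tt'$. They act on centres by $S$ and $R$. So they carry good intervals to good intervals, and limits of centres to limits of centres.

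The map $R$ is a decreasing involution of $(6,\infty)$ and fixes the class $(7,1,4)$. The right endpoint of $I_{(7,1,4)}$ is $\min\mathcal C_5$. So the left endpoint is $R(\min\mathcal C_5)$, and this interval is good. Thus $(6,\infty)$ is the disjoint union of $\mathcal C^+\cup R(\mathcal C^+)$ and good intervals.

The intervals $S^i((6,\infty))$ and the points $S^i(6)$, for $i\ge0$, partition $(z_*,\infty)$. We conclude that $(z_*,\infty)$ is the disjoint union of

- the set $\mathcal C$,
- the rational points $S^i(6)$, which tend to $z_*$, and
- a family of good intervals.

Points of good intervals are obstructed, by Lemmas 5.2(c) and 5.5(a). Points of $\mathcal C$ are irrational, and are unobstructed by Lemma 5.5(c). This proves (2)⇔(3). The accumulation theorem and Theorem B give (1)⇒(3).

It remains to prove (2)⇒(1). Fix $z\in\mathcal C$, and let $c$ and $h$ be as in Lemma 5.2. Then $c(z)=h(z)=1$. To the left of $z$ we have $h(s)=\sqrt{s/z}$, and to the right $h(s)=(1+s)/(1+z)$.

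### A criterion

**Lemma 7.1.** *Suppose that both $\mathcal C$ and the set $\{c>h\}$ accumulate at $z$ from a given side. Then so do the nonsmooth points of $c$.*

*Proof.* Otherwise $c$ is smooth on a bounded open interval $U$ on that side with endpoint $z$. Let $U'$ be a component of $U\cap\{c>h\}$. By Lemma 5.2(b), $c$ is affine on $U'$.

So $c-h$ is convex and positive on $U'$, and it cannot vanish at both ends. It does vanish at every end of $U'$ other than the far end of $U$. Hence there is only one component. By hypothesis it reaches $z$, so $U'=U$.

On some subinterval of $U$, $c$ agrees with one linear piece of some $\mu_e$ with $p\ge q$. As $c(z)=1$, we have $c=1$ or $c(s)=s/z$ on $U$. Since $c>\sqrt{s/z}$ on $U$, the first case holds if $U$ is to the left of $z$, and the second if it is to the right.

In either case, the centre of $e$ lies on the same side of $z$ as $U$, and $\mu_e(z)=1$. Thus $\mathbf a(z)\cdot e=0$. By Lemma 5.5, $I_e$ is an interval of obstructed points abutting $z$ on that side. This contradicts the hypothesis on $\mathcal C$. ∎

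If $\mathcal C$ accumulates at $z$ from the left, then Corollary 3.2 and Lemma 7.1 give an infinite staircase.

### Right endpoints

Otherwise, $z$ is the right endpoint of a good interval $I_e$, with $e=(p,q,t)$. Since $\mathcal C$ has no isolated points, it accumulates at $z$ from the right.

Choose distinct blocking classes $e_k$, orthogonal to $e$, with centres $z_k\to z$. From $e_k\cdot e=0$ we get
$$8q_k\,\mathbf a(z_k)\cdot e=t\Big(t_k-\sqrt{t_k^2-8}\Big)>0 .$$
So $z_k>z$ for large $k$. By Lemma 7.1, it suffices to prove that
$$\mu_{e_k}(z_k)>\frac{1+z_k}{1+z}\qquad\text{for large }k. \tag{7.1}$$

Put
$$u=\frac1{1+z},\quad u_k=\frac1{1+z_k},\quad \sigma=\frac{\tau(z)}{1+z},\quad \sigma_k=\frac{t_k}{p_k+q_k}.$$
Then (7.1) says that $\sigma\sigma_k>1-8u_k(1-u_k)$. Since $\sigma^2=1-8u(1-u)$, this is equivalent to
$$\sigma(\sigma_k-\sigma)>8(u-u_k)(1-u-u_k).$$
The relation $e\cdot e_k=0$ reads $t\sigma_k=p+q-8pu_k$. Subtracting its limit gives $t(\sigma_k-\sigma)=8p(u-u_k)$. As $u>u_k$, we need $p\sigma>t(1-u-u_k)$. This holds for large $k$ provided that
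$$p\,\tau(z)>t(z-1). \tag{7.2}$$

Let $r=r_t$. At the right endpoint, (5.2) gives $\delta=r\tau$ and $\Gamma=(t-4r)\tau$. We also have the polynomial identity
$$Q(p,q)(z-1)=\Gamma(p-q)-2\delta(p+q).$$
Using $Q(p,q)=t^2-8$ and $rt=1+r^2$, we find
$$\frac{t^2-8}{\tau}\big(p\tau-t(z-1)\big)=(t^2-2)q-2p+2r^2(3p-q).$$
Now $(p-3q)^2=t^2-8+8q^2\le t^2q^2$, so $p\le(t+3)q$. The right side is therefore greater than $(t-4)(t+2)q$. On $\mathbb P^1\times\mathbb P^1$ the integer $t$ is even, so $t\ge4$. This proves (7.2) and Theorem A. ∎

## 8. Three conjectures of Farley et al.

Since $S(\mathcal C)\subset\mathcal C$, Usher's Brahmagupta move $S$ takes every staircase polydisk to a staircase polydisk. This contains [F+, Conjecture 4.4.1]. The next result is [F+, Conjecture 1.1.2]. Its case $n=2$ is the main theorem of [F+].

**Corollary 8.1.** *For $n\ge2$ let*
$$\beta_n=\frac12+\frac{(2n+1)\sqrt{n(n^3+2n^2-1)}}{2n(n+1)} .$$
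*Then $P(1,\beta_n)$ has an infinite staircase accumulating at $[\overline{2n+4,2n+2,2n,2n-2}]$. It has outer corners at points $z_0<z_1<\cdots$ satisfying*
$$z_{k+2}=[2n+4,2n+2,2n,2n-2,z_k].$$

*Proof.* Put $m=2n+1$. The stated accumulation point is $z=\zeta_m(1+)\in\mathcal C$. It is the left endpoint of $I_e$ for $e=e_{(1,1)}$. This class has $q=2n+1$ and bidegree $(2n^2+4n+1,\,2n+2)$.

Let $\beta$ correspond to $z$, and rescale so that $\omega=(\beta,1)$. The endpoint condition says that $y=\omega\cdot A_e/q$ is a root of $y^2-2(1+\beta)y+2\beta$. This simplifies to
$$(n+1-\beta)(n+\beta)=1+\frac1{4n(n+1)}, \tag{8.1}$$
whose positive root is $\beta_n$.

Let $e_k=e_{(k,k+1)}$, with centre $z_k<z$ and bidegree $A_k=(d_k,f_k)$. The recursion for $z_k$ is read off from the grid. By Section 6, the triples satisfy $e_{k+1}=te_k-e_{k-1}$ with $t=m^2-3$. Also $A_0=(n+1,1)$ and $d_1=td_0-n$.

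Put $r=r_t$ and $\varepsilon_k=d_k-\beta f_k$. Since $d_k/f_k\to\beta$, the recursion gives $\varepsilon_k=\varepsilon_0r^k$. Since $d_1\le d_0/r$, it also gives $d_k\le d_0r^{-k}$. By (8.1),
$$0<d_k\varepsilon_k\le d_0\varepsilon_0<\beta .$$
So the class
$$p_kq_k\,\omega-(\omega\cdot A_k)A_k=(\beta-d_k\varepsilon_k,\ 1+f_k\varepsilon_k)$$
is ample.

Pairing it with $\omega$ shows that $\mu_{e_k}(z_k)$ exceeds the volume bound. For a perfect class $e'\ne e_k$, pair it with $A_{e'}$ and use $e'\cdot e_k\ge0$. This gives $\mu_{e'}(z_k)<\mu_{e_k}(z_k)$. By Lemma 5.2(b), the embedding function equals $\mu_{e_k}$ near $z_k$, so it has an outer corner there. ∎

Finally, let $f$ subtract one from each continued fraction entry. It is defined on the numbers whose entries are all at least two. The following is [F+, Conjecture 1.2.1].

**Corollary 8.2.** *Let $\beta\ge\sqrt3$ and $z=\operatorname{acc}P(1,\beta)$. Then $P(1,\beta)$ has an infinite staircase if and only if $f(z)$ is defined and is the accumulation point of an infinite staircase of $H_b$ for some $b\in[1/3,1)$.*

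*Proof.* By Theorem B, we may assume that $z$ is irrational. The condition $\beta\ge\sqrt3$ means that $z\ge[\overline{6,2}]=R(\min\mathcal C_5)$. By Theorem A, the staircase values in this range are $[\overline{6,2}]$ and the points of $\mathcal C_m$ for odd $m\ge5$.

On $\mathbb F_1$, the interval $I_{(6,1,3)}$ has endpoints $[\overline{5,1}]$ and $\min\mathcal C_4$. The first is a staircase value [BHM]. By Proposition 6.3 and Lemma 5.5, the unobstructed points above it are exactly those of $\mathcal C_m$ for even $m\ge4$. They are irrational, so they are staircase values by the criterion of [MPW] quoted in Section 1.

The map $f$ is strictly increasing on the irrational numbers in its domain. It sends $[\overline{6,2}]$ to $[\overline{5,1}]$, and $\mathcal C_m$ onto $\mathcal C_{m-1}$. The result follows. ∎
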